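\documentclass{amsart}
\usepackage{amssymb,booktabs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\nd}{nd}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Db}{\overline{\Delta}}
\newcommand{\Vb}{\overline{V}}
\newcommand{\tD}{\tilde{D}}
\newcommand{\tE}{\tilde{E}}

\title{Half fibers and embeddings of minimal degree of Enriques surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cossec showed that an unnodal Enriques surface carries ten half fibers any two of which meet once. We determine the maximal number of such half fibers, the non-degeneracy invariant, for every Enriques surface in every characteristic. In characteristic not two it is $10$ unless the surface contains a $D_7$ or $E_7$ configuration of smooth rational curves, and then it is $4$, $7$, $8$ or $9$. The value $5$ occurs, but only in characteristic two, and the value $6$ never does. We also find the least degree of a projective embedding of every Enriques surface in characteristic not two. It is $10$, $14$, $20$, $22$, $30$ or $70$.
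\end{abstract}
\maketitle

\section{Introduction}
Let $Y$ be an Enriques surface over an algebraically closed field $k$, and let $S_Y\cong E_{10}$ be its numerical lattice. The fiber class of a genus one fibration of $Y$ is twice a primitive nef class, called a \emph{half fiber}. Half fibers $f_1,\dots,f_c$ with $f_i.f_j=1$ for $i\neq j$ form a \emph{$c$-sequence}. The largest $c$ for which one exists is the \emph{non-degeneracy invariant} $\nd(Y)$ of Cossec and Dolgachev \cite{CD}.

This number lies between $1$ and $10$ and governs the classical projective models of $Y$. A $2$-sequence maps $Y$ two-to-one onto a quartic del Pezzo surface, and Enriques' sextic comes from a $3$-sequence. A $10$-sequence amounts to an ample Fano polarization, which embeds $Y$ in $\PP^5$ with degree $10$. No embedding has smaller degree. We write $d(Y)$ for the least degree $h^2$ of a very ample class $h$ on $Y$.

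Cossec \cite{Cos} proved that $\nd(Y)=10$ if $Y$ contains no smooth rational curve. At the other extreme, Martin, Mezzedimi and Veniani \cite{MMV1,MMV2} classified the surfaces with $\nd(Y)\leq 3$, refining work of Cossec and Dolgachev, and showed that they exist only in characteristic two. Moschetti, Rota and Schaffler \cite{MRS1,MRS2} computed $\nd(Y)$ by computer aided methods for the $155$ families of $(\tau,\bar\tau)$-generic complex surfaces of Brandhorst and Shimada \cite{BS}, and proved upper bounds for their specializations. They found the values $4,7,8,9,10$, and note that they know of no surface with invariant $5$ or $6$.

We determine $\nd(Y)$ for all Enriques surfaces, and $d(Y)$ for all Enriques surfaces in characteristic not two. A $D_8$ configuration of smooth rational curves spans a sublattice of $S_Y$ which is either primitive or of index two in its primitive closure. We reserve the symbol $D_8$ for the first case and write $D_8'$ in the second.

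\begin{theorem}\label{thm:odd}
Let $Y$ be an Enriques surface in characteristic not two. Then $\nd(Y)$ and $d(Y)$ are given by the first column of the following table for which $Y$ contains a configuration of smooth rational curves of the indicated type.
\[
\begin{array}{c|ccccccc}
 & E_8 & D_9 & E_7 & D_8 & D_8' & D_7 & \text{none of these}\\ \hline
\nd(Y) & 4 & 7 & 7 & 8 & 8 & 9 & 10\\
d(Y) & 70 & 30 & 22 & 20 & 14 & 14 & 10
\end{array}
\]
\end{theorem}

Every column occurs over $\CC$, for instance among the surfaces of \cite{BS}.

\begin{corollary}
In characteristic not two, an Enriques surface is isomorphic to a surface of degree $10$ in $\PP^5$ if and only if it contains no $D_7$ and no $E_7$ configuration of smooth rational curves. It always has an embedding of degree at most $70$, and this bound is optimal.
\end{corollary}

To include characteristic two, let $\Delta(Y)\subseteq S_Y$ be the orbit of the classes of smooth rational curves under the group $W(Y)$ generated by their reflections. Let $\Db(Y)$ be its image in $S_Y\otimes\FF_2$, viewed as a graph in which $x$ and $y$ are joined if $x.y=1$. In characteristic not two this is Nikulin's root invariant \cite{Nik}. In Section \ref{sec:components} we list the possible connected components and name them after Dynkin diagrams.

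\begin{theorem}\label{thm:all}
Let $Y$ be an Enriques surface in any characteristic. Suppose that $\Db(Y)$ has a component $\sigma$ of one of the types below, and set $n=\#(\Db(Y)\setminus\sigma)$. Then $\nd(Y)$ is as follows.
\begin{center}
\begin{tabular}{ll}
\toprule
type of $\sigma$ & $\nd(Y)$\\ \midrule
$T_{2,3,7}$ & $1$\\
$\tE_8$ & $2$\\
$T_{2,4,5}$ & $3$ if $n=0$, and $2$ otherwise\\
$E_8,\ \tD_8,\ T_{3,3,4}$ & $4$\\
$\tE_7$ & $5$ if $n=0$, and $4$ otherwise\\
$E_7,\ D_9,\ \tE_6,\ \tD_7$ & $7$\\
$D_8,\ D_8',\ \tD_6$ & $8$\\
$D_7$ & $9$\\
$\tD_5$ & $9$ if $n<12$, and $8$ if $n=12$\\
$\tD_4$ & $10$ if $n<8$, \ $9$ if $8\leq n<24$, \ $8$ if $n=24$\\
\bottomrule
\end{tabular}
\end{center}
If there is no such component, then $\nd(Y)=10$.
\end{theorem}

\begin{corollary}\label{cor:values}
The non-degeneracy invariants of Enriques surfaces are exactly the numbers $1,2,3,4,5,7,8,9,10$. The values $1,2,3,5$ occur only in characteristic two.
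\end{corollary}

\begin{remark}
The cases with $\nd(Y)\leq3$ recover the surfaces of \cite{MMV1,MMV2} in terms of their root invariants. We do not claim that every pair $(\sigma,n)$ in the table is realized by a surface. The bound $70$ fails in characteristic two: if $\nd(Y)=1$, then every root lies in $\Delta(Y)$, and the least degree of an ample class is that of the Weyl vector, $1240$.
\end{remark}

Our starting point is the theorem of Brandhorst and Gonz\'alez-Alonso \cite{BG1} that $W(Y)$ and the automorphisms of $Y$ generate a group containing the $2$-congruence subgroup of $O^+(S_Y)$. Brandhorst, Martin and Schnieders \cite{BMS} extended it to characteristic two. It reduces both of our problems to one question: when can two sets of roots in $S_Y\otimes\FF_2$ be made disjoint by an isometry? If all components of $\Db(Y)$ are small, then $\Db(Y)$ lies in the union of a subspace and its orthogonal complement, and a few explicit binary codes of length ten produce a $10$-sequence. If one component is large, counting arguments give upper bounds, and we show that they are attained.

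\subsection*{Plan of the paper}
Section \ref{sec:prelim} fixes notation for $E_{10}$ and its reduction modulo two. Section \ref{sec:nef} translates the geometric questions into finite ones. Section \ref{sec:components} lists the components of a root invariant. Theorem \ref{thm:all} is proved in Sections \ref{sec:ten} and \ref{sec:fewer}, and Theorem \ref{thm:odd} in Section \ref{sec:degree}. In Section \ref{sec:five} we construct a surface with $\nd(Y)=5$.

\section{Preliminaries and Notation.}\label{sec:prelim}

\subsection{The Vinberg lattice}
The lattice $E_{10}$ is generated by vectors $f_1,\dots,f_{10}$ with $f_i.f_j=1-\delta_{ij}$, together with $\omega_{10}=\frac13(f_1+\dots+f_{10})$. A \emph{root} is a vector of square $-2$. The roots
\[e_i=f_{i+1}-f_i\quad(1\leq i\leq 9),\qquad e_{10}=\omega_{10}-f_8-f_9-f_{10}\]
form a basis. Its diagram is the chain $e_1,\dots,e_9$ with $e_{10}$ joined to $e_7$. The dual basis consists of $\omega_i=f_1+\dots+f_i$ for $i\leq7$, of $\omega_8=2\omega_{10}-f_9-f_{10}$, $\omega_9=\omega_{10}-f_{10}$ and $\omega_{10}$. For $i\leq j\leq 7$ we have
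\begin{equation}\label{eq:gram}
\begin{gathered}
\omega_i.\omega_j=i(j-1),\quad \omega_i.\omega_8=4i,\quad \omega_i.\omega_9=2i,\quad \omega_i.\omega_{10}=3i,\\
\omega_8^2=18,\quad \omega_9^2=4,\quad \omega_{10}^2=10,\quad
\omega_8.\omega_9=9,\quad \omega_8.\omega_{10}=14,\quad \omega_9.\omega_{10}=7.
\end{gathered}
\end{equation}

By Vinberg \cite{Vin}, the group $O^+(E_{10})$ of isometries preserving the positive cone is generated by the reflections in the $e_i$. It is transitive on roots and surjects onto $O(E_{10}\otimes\FF_2)$. Every $h\in E_{10}$ in the positive cone is conjugate to a unique \emph{dominant} vector $\sum c_i\omega_i$ with all $c_i\geq0$. For dominant $h$, the roots orthogonal to $h$ form a finite root system with basis $\{e_i\mid c_i=0\}$, which we call the \emph{diagram of $h$}. Moreover
\[\phi(h):=\min\{|h.f| \mid 0\neq f\in E_{10},\ f^2=0\}=h.\omega_1.\]

\subsection{Closed sets}
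Let $V=E_{10}\otimes\FF_2$ with the quadratic form $q(x)=x^2/2$. In a quadratic space over $\FF_2$, a vector is a \emph{root} if $q(x)=1$ and \emph{isotropic} otherwise. We write $H$ and $N$ for the nondegenerate planes with one and three roots, and $[0]$, $[1]$ for the lines without and with a root. Juxtaposition denotes orthogonal sums. Thus $N^2\cong H^2$, $N[1]\cong H[1]$ and $V\cong H^5$. The spaces $H^2$, $HN$, $H^3$, $H^2N$ have $6$, $10$, $28$, $36$ roots. The first two are determined among all four-dimensional spaces by these numbers.

We use Witt's theorem throughout: every isometry between subspaces of $V$ extends to $V$. In particular, if $K$ is totally isotropic, then every isometry of $K^\perp/K\cong H^{5-\dim K}$ lifts to an isometry of $V$ fixing $K$ pointwise.

A set $\Gamma$ of roots is \emph{closed} if $x+y\in\Gamma$ whenever $x,y\in\Gamma$ and $x.y=1$. Its \emph{components} are those of the graph defined by $x.y=1$. Different components are orthogonal. The group generated by the reflections in a component is transitive on it and fixes the other components pointwise. Two closed sets in $V$ \emph{can be separated} if some isometry of $V$ makes them disjoint.

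\subsection{Frames}
A \emph{frame} is an $O(V)$-translate of the basis $(f_1,\dots,f_{10})$ of $V$. We denote its members by the same letters. The \emph{word} of $x\in V$ is the set $\{i\mid x.f_i=1\}$, and its \emph{weight} $w(x)$ is the size of this set. The word of $\sum_{i\in I}f_i$ is $I$ if $\#I$ is even, and the complement of $I$ otherwise. It follows that
\[q(x)\equiv\binom{w(x)}2 \pmod 2.\]
The vectors of weight two are the sums $f_i+f_j$. If $w(x)$ is even, then $x.y$ is the parity of the intersection of the two words. Witt's theorem gives the following.

\begin{lemma}\label{lem:frame}
Let $U\subseteq V$ be a subspace, and let $\ell_1,\dots,\ell_{10}$ span its dual $U^*$. Put $w(u)=\#\{i\mid \ell_i(u)=1\}$. There is a frame with $f_i.u=\ell_i(u)$ for all $u\in U$ if and only if $q(u)\equiv\binom{w(u)}2$ on $U$. In such a frame, $f_i+f_j\in U^\perp$ if and only if $\ell_i=\ell_j$. No sum $f_i+f_j$ lies in $U$ if $w$ omits the value $2$ on $U$.
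\end{lemma}

Whenever a frame and a subspace are under discussion, $\ell_i$ denotes the linear form that $f_i$ induces on the subspace.

For a frame and a set $I$ of indices, put
\[z_j=f_1+\dots+f_j,\quad A(I)=\{f_i+f_j\mid i\neq j\in I\},\quad D(I;z)=A(I)+\{0,z\}.\]
For dominant $h$ with $h^2>0$, let $\Phi_h\subseteq V$ be the reduction of the set of roots orthogonal to $h$. It is closed. Since $e_{10}\equiv z_7$, we find
\begin{equation}\label{eq:Phi}
\begin{aligned}
\Phi_{\omega_{10}}&=A(1,\dots,10),\\
\Phi_{\omega_2+\omega_9}&=A(1,2)\cup D(3,\dots,9;z_9),\\
\Phi_{\omega_3+\omega_9}&=A(1,2,3)\cup D(4,\dots,9;z_9),\\
\Phi_{\omega_2+\omega_5+\omega_9}&=A(1,2)\cup A(3,4,5)\cup D(6,\dots,9;z_9),\\
\Phi_{\omega_1+\omega_5+\omega_9}&=A(2,\dots,5)\cup D(6,\dots,9;z_9),\\
\Phi_{\omega_5}&=A(1,\dots,5)\cup D(6,\dots,10;z_5),\\
\Phi_{\omega_6}&=A(1,\dots,6)\cup A(7,\dots,10)\cup\{z_6+f_i\mid i\geq7\}.
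\end{aligned}
\end{equation}
Reading these formulas in all frames gives all translates of the $\Phi_h$.

Let $\Gamma\subseteq V$ be closed. We call frame vectors $f_i$, $i\in I$, \emph{free} if $A(I)\cap\Gamma=\emptyset$. Let $\nd(\Gamma)$ be the largest number of free vectors in any frame.

\section{The nef cone modulo two.}\label{sec:nef}
Let $Y$ be an Enriques surface in any characteristic. We identify $S_Y$ with $E_{10}$ so that the positive cones agree. We need the following standard facts; see \cite[\S\S2.2, 2.4]{CDL}.
\begin{itemize}
\item The hyperplanes $r^\perp$, $r\in\Delta(Y)$, cut the positive cone into chambers. The group $W(Y)$ permutes them transitively, and one of them is the ample cone.
\item Up to sign, each $r\in\Delta(Y)$ is a sum of classes of smooth rational curves.
\item The half fibers are the primitive nef classes of square zero.
\item An ample class $h$ is very ample if and only if $\phi(h)\geq3$.
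\end{itemize}
Since $\Delta(Y)$ is stable under its own reflections, $\Db(Y)$ is closed.

Let $G_Y$ be the group generated by $W(Y)$ and the image of $\operatorname{Aut}(Y)$. Let $G_0$ be the kernel of $O^+(E_{10})\to O(V)$.

\begin{theorem}[{\cite[Proposition 3.10]{BG1}, \cite[Theorem 3.4]{BMS}}]\label{thm:G0}
In every characteristic, $G_0\subseteq G_Y$.
\end{theorem}

The next lemma is known in characteristic not two \cite{BG2}.

\begin{lemma}\label{lem:lift}
A root of $S_Y$ lies in $\Delta(Y)$ if and only if its reduction lies in $\Db(Y)$.
\end{lemma}
\begin{proof}
The set $\Delta(Y)$ is stable under $G_Y$ and under $-1$. So it suffices to show that two roots with the same reduction are $G_0$-conjugate up to sign. As $O^+(E_{10})$ is transitive on roots, this holds if the stabilizer of $\pm r$ surjects onto the stabilizer of $\bar r$ in $O(V)$.

The latter group is $\ZZ/2\times\mathrm{Sp}_8(\FF_2)$ and is generated by the reflections in the roots of $\bar r^\perp$. Now $r^\perp\cong \mathrm{II}_{1,1}\oplus E_7$. Let $x=(a,b,y)\neq\bar r$ be a root of its reduction. If $a=1$, we lift $a$ to $1$, lift $y$ arbitrarily, and choose the lift of $b$ so that the square is $-2$. The case $b=1$ is symmetric. If $a=b=0$, then $y$ is one of the $63$ reductions of roots of $E_7$. So $x$ always lifts to a root of $r^\perp$, and all the reflections lift.
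\end{proof}

\begin{proposition}\label{prop:dict}
\begin{enumerate}
\item A dominant vector $h$ with $h^2>0$ is conjugate under $O^+(E_{10})$ to an ample class if and only if $\Phi_h$ and $\Db(Y)$ can be separated.
\item $\nd(Y)=\nd(\Db(Y))$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) A class in the positive cone is $W(Y)$-conjugate to an ample class exactly when it is orthogonal to no element of $\Delta(Y)$. Now use Lemma \ref{lem:lift} and the surjectivity of $O^+(E_{10})\to O(V)$.

(2) Let $F_1,\dots,F_c$ be a $c$-sequence. The root $F_i-F_j$ has product $-1$ with $F_i$ and $1$ with $F_j$, so it is not in $\Delta(Y)$. By Lemma \ref{lem:lift} its reduction is not in $\Db(Y)$. No nonempty sum of an even number of the $F_i$ vanishes in $V$, because it has odd product with each of its terms. Hence Witt's theorem provides a frame with $f_i+f_j=F_i+F_j$ in $V$ for $i,j\leq c$. This shows $\nd(Y)\leq\nd(\Db(Y))$.

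Conversely, suppose that a frame has $c\geq2$ free vectors. Lifting it, we obtain isotropic $f_1,\dots,f_c\in S_Y$ in the closure of the positive cone with $f_i.f_j=1$ and $f_i-f_j\notin\Delta(Y)$ for $i\neq j$. After applying $W(Y)$, their sum is nef. Suppose that $f_i$ is not nef. Then some smooth rational curve $r$ has $a=r.f_i<0$, and hence $b=r.f_j>0$ for some $j$. Write $r=bf_i+af_j+r'$, with $r'$ in the negative definite lattice $\langle f_i,f_j\rangle^\perp$. From $-2=2ab+r'^2$ we get $r=f_i-f_j$, a contradiction. So the $f_i$ form a $c$-sequence. Finally, a $1$-sequence always exists.
\end{proof}

\section{The components of a closed set}\label{sec:components}
We use the classification of groups generated by transvections over $\FF_2$, due to Janssen \cite{Jan} and Brown and Humphries \cite{BH}. The form below is recalled in \cite[\S2]{Sev}.

\begin{theorem}\label{thm:janssen}
Let $B$ be a basis of a quadratic space over $\FF_2$ of dimension at least $3$. Suppose that $B$ consists of roots and has connected graph, and let $\sigma$ be the smallest closed set containing $B$. Then $\sigma$ is also generated by a basis whose graph is a tree. If the tree contains $E_6$, then $\sigma$ is the set of all roots outside the radical. Otherwise the tree can be chosen to be a path with some leaves attached to its last vertex.
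\end{theorem}

A component consisting of one root has type $A_1$. Let $\sigma\subseteq V$ be any other component of a closed set. Apply the theorem to the standard basis of $\FF_2^{\sigma}$, with the form pulled back from $V$, and take images in $V$. There are two cases.

\subsection*{Case (O)}
The span of $\sigma$ contains the span $H^2N$ of an $E_6$ diagram, and $\sigma$ consists of all roots of this span outside its radical. Then $\sigma^\perp$ is a subspace of $HN$, and its isometry class determines $\sigma$ up to $O(V)$. We name the nine possibilities as follows.
\[
\begin{array}{c|ccccccccc}
\sigma & E_6&E_7&\tE_6&E_8&T_{3,3,4}&\tE_7&\tE_8&T_{2,4,5}&T_{2,3,7}\\ \hline
\sigma^\perp & HN&H[1]&N[0]&H&N&[1][0]&[0]&[1]&0
\end{array}
\]

\subsection*{Case (A)}
There are $m\geq2$ and vectors $x_0,\dots,x_m$ such that
\[\sigma=\{x_a+x_b\mid a\neq b\}+K,\]
where all $x_a+x_b$ are roots and $K$ is totally isotropic and orthogonal to $\sigma$. Indeed, $K$ is spanned by the differences of the leaves, and the $x_a$ are the partial sums along the path extended by one leaf.

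If $m=3$, we may add $x_0+\dots+x_3$ to $K$ and take $m=2$. So assume $m\neq3$. The only possible linear relation between the $x_0+x_a$ modulo $K$ is $\sum x_a\in K$, and it requires $4\mid m+1$. For $m=2,4,6,8,10$ the $x_0+x_a$ span $N$, $HN$, $H^3$, $H^4$, $H^4N$. These must embed in $H^{5-\dim K}$. This leaves the following types, each unique up to $O(V)$. A prime indicates the relation $\sum x_a\in K$, which also holds for $\tD_8$.
\begin{itemize}
\item $\dim K=0$: $A_m$ for $m=2,4,\dots,9$, and $A_7'$.
\item $\dim K=1$: $A_3$ for $m=2$, $D_{m+1}$ for $m=4,\dots,8$, and $D_8'$.
\item $\dim K=2$: $D_4$ for $m=2$, and $\tD_{m+1}$ for $m=4,\dots,7$.
\item $\dim K=3$: $\tD_4$, with $m=2$.
\end{itemize}
We will need the following orthogonal complements.
\[
\begin{array}{c|cccccccc}
\sigma & A_4&A_5&A_6,A_7'&D_5&D_6&D_7,D_8'&\tD_6&\tD_8\\ \hline
\sigma^\perp & H^2N&H^2[1]&H^2&HN[0]&H[1][0]&H[0]&[1][0]^2&[0]^2
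\end{array}
\]
Counting roots shows that the types $A_4$, $A_5$, $D_5$, $D_8'$, $\tD_4$, $\tD_6$, $\tD_8$ also consist of all roots of their span outside its radical.

The reduction of the roots of an irreducible definite root sublattice $R\subseteq E_{10}$ has the type of $R$. The only exceptions are $A_7$ and $D_8$ of index two in their primitive closure, which give $A_7'$ and $D_8'$.

\begin{proposition}[{\cite[Proposition 1.1]{BG2}, after \cite{Nik}}]\label{prop:ADE}
In characteristic not two, every component of $\Db(Y)$ is the reduction of the set of roots of a lattice spanned by a connected $ADE$ configuration of smooth rational curves on $Y$.
\end{proposition}

\section{Ten half fibers}\label{sec:ten}

\begin{lemma}\label{lem:codes}
Let $U\subseteq V$ be isometric to one of
\[HN,\quad H^2,\quad HN[0],\quad H^2[1],\quad H^2[0],\quad H[1][0],\quad H[0]^2.\]
Then there is a frame in which no sum $f_i+f_j$ lies in $U\cup U^\perp$.
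\end{lemma}
\begin{proof}
By Lemma \ref{lem:frame} we need a binary code of length ten of each type, with no word of weight two and with ten distinct coordinate functions.

For $HN$, index the coordinates by the edges of the complete graph $K_5$ and take the space of cuts. It has five words of weight $4$ and ten of weight $6$.

For $H^2$, arrange nine coordinates in a $3\times3$ grid. Take the code spanned by the unions of two rows and the unions of two columns. It has nine words of weight $4$ and six of weight $6$.

Adjoining an orthogonal word of odd weight to either code creates no new words of even weight. In the first code, a pentagon gives $HN[0]$ and a triangle gives $HN[1]\cong H^2[1]$. In the second, the word supported on the tenth coordinate gives $H^2[0]$.

The last two types have dimension four. Fix a hyperplane $P\subseteq U^*$. First take for the $\ell_i$ the seven nonzero elements of $P$ and three distinct elements $a,b,c\notin P$. All nonzero weights are at least $3$, and $q=ab+bc+ca$ has type $H[1][0]$. Next take the eight elements outside $P$ and two distinct nonzero $a,b\in P$. All nonzero weights are at least $4$, and $q=ab$ has type $H[0]^2$.
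\end{proof}

Let $K\subseteq V$ be totally isotropic of dimension three. Then $K^\perp/K\cong N\oplus N$, and every root of this space lies in one of the two summands. Hence
\begin{equation}\label{eq:tau}
\{\text{roots of }K^\perp\}=\tau\sqcup\tau'
\end{equation}
for two mutually orthogonal sets of type $\tD_4$. Each of them is a union of three cosets of $K$. Two roots of the same set are orthogonal exactly when they are congruent modulo $K$.

\begin{proposition}\label{prop:ten}
Let $\Gamma$ be closed, with all components of type $A_1,\dots,A_9$, $A_7'$, $D_4$, $D_5$, $D_6$ or $E_6$. Then $\nd(\Gamma)=10$.
\end{proposition}
\begin{proof}
\emph{Step 1.} Suppose that a component $\sigma$ has type $A_4$, $A_5$, $A_6$, $A_7'$, $D_5$, $D_6$ or $E_6$. Then $\Gamma\subseteq\langle\sigma\rangle\cup\sigma^\perp$, and Lemma \ref{lem:codes} applies to one of these two subspaces.

\emph{Step 2.} Suppose that $\sigma$ has type $A_7$, $A_8$ or $A_9$. In some frame $\sigma=A(1,\dots,j)$ with $j\geq8$. The roots of $\sigma^\perp$ are among $z_{10}$ and $f_9+f_{10}$. So we may assume $\Gamma=A(1,\dots,10)\cup\{z_{10}\}$.

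Index the coordinates by the edges of $K_5$. The orthogonal complement of the cut space is the cycle space $Z\cong H^2N$. It has no word of weight two, and it contains the root $z_{10}$, whose word consists of all edges. The space $X=\langle f_1,\dots,f_6\rangle$ is isometric to $H^2N$ as well and contains the root $z_6$. Choose $g\in O(V)$ with $g(X)=Z$ and $g(z_6)=z_{10}$.

If $i,j\leq6$, then $g(f_i+f_j)$ is a cycle. If $i,j>6$, it is a cut. If $i\leq6<j$, it has product $1$ with $z_{10}$ and hence odd weight. Finally, $g(z_{10})=z_{10}+g(f_7+\dots+f_{10})$ is the complement of a cut. So $g(\Gamma)$ has no word of weight two.

\emph{Step 3.} It remains to treat components of types $A_1$, $A_2$, $A_3$, $D_4$. Write those with more than one element as $(N_i\setminus0)+K_i$ with $N_i\cong N$, for $1\leq i\leq s$. The $K_i$ and the isolated roots span a subspace $T$, orthogonal to all $N_i$, on which the bilinear form vanishes. Let $T_0$ be the kernel of the linear form $q|_T$. It contains all $K_i$.

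Assume $s\geq2$. Then $U=N_1+N_2+T_0\cong H^2[0]^t$ with $t\leq3$, and $\Gamma\subseteq U\cup U^\perp$. If $t\leq1$, Lemma \ref{lem:codes} applies to $U$. If $t=2$, it applies to $U^\perp\cong H[0]^2$. If $t=3$, put $K=T_0$.

Assume $s\leq1$. Enlarge $T$ to a subspace of dimension at least four, still orthogonal to the $N_i$, on which the bilinear form vanishes. Let $K$ be a three-dimensional subspace of the kernel of $q$ on it.

In the cases left open, $\Gamma\subseteq K^\perp$. So $\Gamma\subseteq\tau\cup\tau'$ as in \eqref{eq:tau}, and $\Gamma$ contains neither $\tau$ nor $\tau'$. Apply Lemma \ref{lem:frame} to $K$, taking for the $\ell_i$ the eight elements of $K^*$, followed by $0$ and some $a\neq0$. Exactly two sums $r,r'$ of frame vectors lie in $K^\perp$, and they are orthogonal. We have $r+r'\notin K$, since $r+r'$ has product $1$ with the $f_i$ for which $\ell_i=0$. So, after relabeling, $r\in\tau$ and $r'\in\tau'$. Reflections in $\tau$ and in $\tau'$ now move $r$ and $r'$ independently out of $\Gamma$.
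\end{proof}

\section{Fewer than ten half fibers}\label{sec:fewer}
In this section $\Gamma$ is closed, $\sigma$ is a component of a type listed in Theorem \ref{thm:all}, and $n=\#(\Gamma\setminus\sigma)$. We put $U=\sigma^\perp$, so that $\Gamma\subseteq\sigma\cup U$. We show that $\nd(\Gamma)$ has the value in the table. Together with Propositions \ref{prop:dict} and \ref{prop:ten}, this proves Theorem \ref{thm:all}.

\subsection{Components that fill a subspace}
Let $\sigma$ be of type $D_8'$, $\tD_6$ or $\tD_8$, or of any type in case (O) other than $E_6$. Then $\delta=\dim U\leq3$, and $\sigma$ consists of all roots of $U^\perp$ which are not in $U$.

\emph{Upper bounds.} Let $f_1,\dots,f_c$ be free. If $\ell_i=\ell_j$ on $U$ for $i<j\leq c$, then $f_i+f_j$ lies in $U\cap U^\perp$. Any two such sums are orthogonal, so the pairs $\{i,j\}$ are disjoint. Let $t$ be their number. Their sums span a $t$-dimensional subspace of $U$. The other $c-2t$ forms $\ell_i$ vanish on it and are distinct. Therefore
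\[c\leq 2t+2^{\delta-t}.\]

For $\delta=0$ this gives $c\leq1$. For $\delta=1,2$ it gives $c\leq2^\delta$, unless $t=\delta$, when $c\leq 2^\delta+1$. In that case $U$ is spanned by mutually orthogonal roots outside $\Gamma$. So $n=0$, and $\sigma$ has type $T_{2,4,5}$ or $\tE_7$.

For $\delta=3$ it gives $c\leq8$, with equality only if $\ell_1,\dots,\ell_8$ exhaust $U^*$. Then $q|_U=\ell_9\ell_{10}$ by Lemma \ref{lem:frame}. This excludes $U\cong H[1]$ and $U\cong N[0]$, so $c\leq7$ for $E_7$ and $\tE_6$.

\emph{Lower bounds.} In each of the following choices the weight $2$ does not occur on $U$. Hence frame vectors with distinct $\ell_i$ are free.
\begin{itemize}
\item For $U\cong H[0]$ or $[1][0]^2$, write $q=ab$. Take all of $U^*$, followed by $a,b$. This gives $c=8$.
\item For $U\cong H[1]$ or $N[0]$, write $q=aa'+a'a''+a''a$. In the first case the three forms are independent, and in the second their sum is zero. Take $U^*\setminus0$, followed by $a,a',a''$. This gives $c=7$.
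\item For $U\cong H$, $[1][0]$, $[0]^2$, $N$, take the three nonzero forms with multiplicities $(1,2,3)$, $(1,2,2)$, $(2,2,2)$, $(3,3,3)$ respectively. Fill up with zeros. This gives $c=4$.
\item For $U\cong[1]$ or $[0]$, take the nonzero form three or four times and fill up with zeros. This gives $c=2$.
\end{itemize}
Finally, let $n=0$. For $T_{2,4,5}$ choose a frame with $U=\langle f_1+f_2\rangle$; then $f_1,f_2,f_3$ are free. For $\tE_7$ choose one with $U=\langle f_1+f_2,f_3+f_4\rangle$; then $f_1,\dots,f_5$ are free.

\subsection{The types $D_7$, $D_8$, $D_9$}\label{sec:Dn}
Let $\sigma$ have type $D_j$ with $j\in\{7,8,9\}$ and $K=\{0,\kappa\}$. We identify $\Vb=\kappa^\perp/K$ with the space of even subsets of a nine-element set $\Omega$, with $q(x)=\#x/2$. Its roots have size $2$ or $6$, and we call those of size $2$ \emph{edges}.

The identification can be chosen so that $\sigma$ is the preimage of the set of edges avoiding $9-j$ \emph{omitted} points. If $j=7$, the rest of $\Gamma$ lies over the edge joining the two omitted points. If $j>7$, then $\Gamma=\sigma$.

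For a closed set $\Psi$, let $\rho(\Psi)$ be the dimension of the span of the edges in the image of $\Psi\cap\kappa^\perp$. These edges form a disjoint union of complete graphs. If $\Psi\cap\sigma=\emptyset$, then each of these graphs has at most one vertex that is not omitted. Hence
\begin{equation}\label{eq:rho}
\Psi\cap\sigma=\emptyset\quad\Longrightarrow\quad\rho(\Psi)\leq 9-j.
\end{equation}

\begin{lemma}\label{lem:edges}
Let $\Psi\subseteq\kappa^\perp$ have type $A_3$, $A_4$, $A_5$ or $D_5$, and suppose that $\kappa\notin\langle\Psi\rangle$. Then $\rho(\Psi)$ is at least $1$, $2$, $3$, $3$ respectively. The hypothesis on $\kappa$ is automatic for $A_4$ and $A_5$.
\end{lemma}
\begin{proof}
The last statement holds because the radicals of these two spans contain no nonzero isotropic vector.

For $A_3$, the image of $\Psi$ consists of the differences of four points $y_0,\dots,y_3\in\Vb$ with $\sum y_a\neq0$. If no difference is an edge, the six Hamming distances add up to $36$. As in Plotkin's bound, each of the nine coordinates contributes at most $4$, with equality only if it splits the four points two and two. This forces $\sum y_a=0$, a contradiction.

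For $A_4$ and $A_5$, the relation of differing by an edge therefore divides the five or six points into at most three classes. This gives $\rho\geq2$ and $\rho\geq3$.

For $D_5$, pick $r\in\Psi$ lying over an edge. Take a hyperplane of $\langle\Psi\rangle$ containing neither $r$ nor the radical. Its roots form an $A_4$ in $\Psi$, which supplies two more independent edges.
\end{proof}

\emph{Upper bounds.} Divide $c$ free vectors into two parts according to the value of $f_i.\kappa$, and apply \eqref{eq:rho} and Lemma \ref{lem:edges}. For $j=9$, each part has at most four elements, and a part with four elements has sum $\kappa$. This can happen only once, so $c\leq7$. For $j=8$, no part has five elements, so $c\leq8$. For $j=7$, ten free vectors would give an $A_5$ or two orthogonal copies of $A_4$ in $\kappa^\perp$, and so $\rho\geq3$. Hence $c\leq9$.

\emph{Lower bounds.} Arrange $\Omega$ in a $3\times3$ grid. The unions of two rows span a plane $N_0\cong N$ without edges. Its orthogonal complement is $N^3$, where each summand $N=\{0,1,\alpha,\beta\}$ consists of the even subsets of one row. A triple in $N^3$ is an edge if it has exactly one nonzero entry. It has size $6$ if all three entries are nonzero.

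Take a frame with $\kappa=z_4$. The sums $f_a+f_b$ lying in $\kappa^\perp$ map to an $A_2$ and an orthogonal $A_5$ in $\Vb$. By Witt's theorem we may assume that the $A_2$ spans $N_0$, and that the $A_5$ consists of the differences of
\[(\alpha,0,1),\ (\beta,0,1),\ (1,\alpha,0),\ (1,\beta,0),\ (0,1,\alpha),\ (0,1,\beta).\]
Exactly three of these differences are edges, one in each row. Since permutations of $\Omega$ are isometries, we may place the omitted points on different ones among these three edges. Then only $j-6$ sums lie in $\Gamma$. So there are $16-j$ free vectors, as required.

\subsection{The type $\tD_4$}
In the notation of \eqref{eq:tau} we have $\sigma=\tau$ and $\Gamma\setminus\sigma\subseteq\tau'$. Either $\Gamma\setminus\sigma$ lies in one coset of $K$, or it is connected with $n\in\{3,6,12,24\}$. Call three roots with sum zero a \emph{triangle}.

Take a frame whose forms on $K$ are the eight elements of $K^*$ and two more zeros. The sums lying in $K^\perp$ form a triangle. By Witt's theorem it can be any prescribed triangle of $\tau'$. Thus $\nd(\Gamma)\geq8$. If $n<24$, a triangle through a root outside $\Gamma$ meets $\Gamma$ at most once, so $\nd(\Gamma)\geq9$. The set $\tau'$ has $64$ triangles, eight through each root. So for $n<8$ one of them misses $\Gamma$, and $\nd(\Gamma)=10$.

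If $n=24$, free vectors induce distinct forms on $K$, so $\nd(\Gamma)\leq8$.

If $n=8$, then $\Gamma\setminus\sigma$ is a coset of $K$. If $n=12$, it is a triangle plus a subspace of index two in $K$. In both cases it meets every triangle of $\tau'$. Suppose that a whole frame is free. Then no three $\ell_i\in K^*$ coincide, so there are $t\geq2$ coinciding pairs. Their sums $r_1,\dots,r_t$ are mutually orthogonal roots of $\tau'$. Hence the $r_1+r_i$ span a subspace of $K$ of dimension $t-1$, and $t\leq4$. The remaining $10-2t$ forms are distinct and vanish on this subspace. So $10-2t\leq2^{4-t}$, which is false for $t=2,3,4$. Hence $\nd(\Gamma)\leq9$.

\subsection{The types $\tD_5$ and $\tD_7$}
Now $\dim K=2$. Identify $K^\perp/K\cong H^3$ with the even subsets of an eight-element set, modulo complements. Its $28$ roots are the edges of the complete graph $K_8$. The set $\sigma$ of type $\tD_j$ is the preimage of the edges avoiding $8-j$ omitted vertices. The rest of $\Gamma$ lies over edges between omitted vertices.

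Sort the vectors of a frame into four classes according to $\ell_i\in K^*$. The sums within a class of three vectors lie over a triangle of $K_8$. For five vectors they lie over a $K_5$. For four vectors whose total sum is not in $K$, they lie over a $K_4$. Sums from different classes are orthogonal.

\emph{Upper bounds.} For $\tD_7$, the edges not in the image of $\Gamma$ form a star. So each class contains at most two free vectors, and the sums of such pairs are congruent modulo $K$. As $\dim K=2$, there are at most three pairs, and $c\leq7$.

For $\tD_5$ with $n=12$, the edges not in the image of $\Gamma$ form a bipartite graph. Again each class contains at most two free vectors, and $c\leq8$.

For $\tD_5$ and any $n$, suppose that a whole frame is free. A class with at least three elements gives a triangle containing two of the three omitted vertices. Orthogonal triangles are disjoint, so there is at most one such class. It has at most four elements, since every $K_5$ contains two vertices that are not omitted. So the class sizes are $4,2,2,2$. The word of a nonzero element of $K$ is a union of two classes, so the sum of the large class is not in $K$. This class therefore gives a $K_4$, which must contain all three omitted vertices. The other classes give edges disjoint from it, and hence sums in $\sigma$. This contradiction shows $c\leq9$.

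\emph{Lower bounds.} Take a frame in which the zero form occurs four times and each nonzero form twice. The sums of the three pairs are congruent modulo $K$, so they lie over one edge $e$. The large class gives a $K_4$ disjoint from $e$. For $\tD_7$, omit one vertex of $e$; this leaves seven free vectors.

For $\tD_5$, omit in addition two vertices of the $K_4$. Then exactly one sum lies in $\sigma$ and exactly one lies in $U$, so there are eight free vectors. The roots of $U$ form a set of type $D_4$. If $n<12$, reflections in them move the second sum out of $\Gamma$, and there are nine free vectors.

This completes the proof of Theorem \ref{thm:all}.

\section{Embeddings of minimal degree}\label{sec:degree}
By Proposition \ref{prop:dict}, $d(Y)$ is the least $h^2$ among the dominant $h$ with $\phi(h)\geq3$ for which $\Phi_h$ and $\Db(Y)$ can be separated.

\begin{lemma}\label{lem:small}
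Let $h$ be dominant with $h^2>0$.
\begin{enumerate}
\item If $h^2<14$ and $\phi(h)\geq3$, then $h=\omega_{10}$ or $h=\omega_4$.
\item If $h^2<22$, then $h=\omega_5$, or the diagram of $h$ contains $A_8$, $D_7$ or $E_6$.
\item If $h^2<30$, then the diagram of $h$ contains $A_7$ or $D_5$.
\item If $h^2<70$, then the diagram of $h$ contains $A_4$, or $\Phi_h=\Phi_{\omega_1+\omega_5+\omega_9}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $h=\sum c_i\omega_i$ and $S=\{i\mid c_i>0\}$. All products in \eqref{eq:gram} are nonnegative. They show that for $h^2<30$ the set $S$ is contained in one of
\[\{1,8\},\quad\{1,10\},\quad\{2,10\},\quad\{9,10\},\quad\{1,2,3,9\},\quad\{1,\dots,5\}.\]
The first four leave an $A_7$ and the last two a $D_5$. This proves (3).

For $h^2<22$, either $h=\omega_5$, or $S$ is contained in $\{8\}$, $\{1,10\}$, $\{1,2,9\}$ or $\{1,\dots,4\}$. This proves (2).

For (1), suppose that $h\neq\omega_4,\omega_{10}$. If $c_4$ or $c_{10}$ is positive, then $h^2\geq16$. Otherwise $S\subseteq\{1,2,3,9\}$ and $\phi(h)=c_2+2c_3+2c_9$. The smallest degree with $\phi(h)\geq3$ is then $(\omega_2+\omega_9)^2=14$.

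For (4), assume that $S$ meets every $A_4$ subdiagram. If $7\in S$, then $h^2\geq(\omega_3+\omega_7)^2=84$. If $7\notin S$ and $6\in S$, then $h^2\geq(\omega_2+\omega_6+\omega_9)^2=88$. If $5,6,7\notin S$, then $h^2\geq(\omega_4+\omega_8+\omega_{10})^2=124$. So $S$ contains $5$ and one of $8,9$. Since $(\omega_5+\omega_8)^2=78$, we have $h=\omega_5+\omega_9+h'$ with all coefficients of $h'$ nonnegative. Now
\[44+2h'.(\omega_5+\omega_9)+h'^2<70\]
forces $h'$ to be a multiple of $\omega_1$. It is nonzero because $S$ meets $\{1,2,3,4\}$.
\end{proof}

In the next two propositions $\Gamma$ is closed, $\sigma$ is a component, and $U=\sigma^\perp$. For the types $D_7,D_8,D_9$ we keep the notation of Section \ref{sec:Dn}.

\begin{proposition}\label{prop:upper}
The sets $\Gamma$ and $\Phi_h$ can be separated in the following cases.
\[
\begin{array}{c|ccccc}
\sigma & D_7,\ D_8' & D_8 & E_7 & D_9 & E_8\\ \hline
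h & \omega_2+\omega_9 & \omega_5 & \omega_3+\omega_9 & \omega_6 & \omega_2+\omega_5+\omega_9\\
h^2 & 14&20&22&30&70\\
\phi(h)&3&4&4&5&7
\end{array}
\]
\end{proposition}
\begin{proof}
We start with the three columns involving $\omega_9$. Put $\ell_{10}=0$. Choose $\ell_1,\dots,\ell_9$ in blocks, matching the blocks of indices in \eqref{eq:Phi}:
\[
\begin{array}{lll}
U\cong H[0], & q=ab: & (a,b),\quad U^*\setminus\{a+b\};\\
U\cong H[1], & q=ab+bc+ca: & (a,b,c),\quad U^*\setminus\{0,a+b+c\};\\
U\cong H, & q=ab: & (a,b),\quad (0,a,b),\quad U^*.
\end{array}
\]
In each case $w(u)=4+2q(u)$ for $u\neq0$, so Lemma \ref{lem:frame} gives a frame. The forms within a block are distinct and $\ell_1+\dots+\ell_9=0$. Therefore $\Phi_h\cap U^\perp=\emptyset$. The word of $z_9$ is $\{10\}$, so the elements of $\Phi_h$ have weight at most $3$. Therefore $\Phi_h\cap U=\emptyset$ as well.

For $D_9$, take a frame with $\kappa=f_1+f_2+f_3+f_7$. Then
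\[\Phi_{\omega_6}\cap\kappa^\perp=A(1,2,3)\cup A(4,5,6)\cup A(8,9,10)\cup\{z_6+f_7\}.\]
Its image lies in the union of the summands of a decomposition $\Vb=N^4$. View $\Omega$ as the affine plane over $\FF_3$. For each of the four directions, the unions of two parallel lines span a plane $N$ without edges. These four planes are mutually orthogonal. By Witt's theorem we may move the four summands onto them.

For $D_8$, take a frame with $\kappa=f_1+f_2+f_6+f_7$. Then
\[\Phi_{\omega_5}\cap\kappa^\perp=A(1,2)\cup A(3,4,5)\cup D(6,7;z_5)\cup D(8,9,10;z_5),\]
and $f_1+f_2=f_6+f_7$ in $\Vb$. The image spans a space $N^2[1][0]$. We map it isometrically into $N_0\oplus N^3$ by sending
\begin{gather*}
\langle A(3,4,5)\rangle\to N_0,\qquad \langle A(8,9,10)\rangle\to\{(t,t,t)\mid t\in N\},\\
f_6+f_7\mapsto(\alpha,\beta,1),\qquad z_5\mapsto(1,1,0).
\end{gather*}
The only edge in the image of $\Phi_{\omega_5}\cap\kappa^\perp$ is now $(1,1,1)+(1,1,0)=(0,0,1)$. We place the omitted point on it.
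\end{proof}

\begin{proposition}\label{prop:lower}
In each column of Proposition \ref{prop:upper}, $\sigma$ cannot be separated from $\Phi_{h'}$ for any dominant $h'$ with $\phi(h')\geq3$ and $h'^2<h^2$.
\end{proposition}
\begin{proof}
If the diagram of $h'$ contains $A_m$, then $\Phi_{h'}$ contains a translate of $A(1,\dots,m+1)$. By Section \ref{sec:fewer}, this rules out $A_9$ for all our types, $A_8$ for $D_8$ and $E_7$, $A_7$ for $D_9$, and $A_4$ for $E_8$. We go through the other cases of Lemma \ref{lem:small}, beginning with two observations on a nonzero isotropic vector $\kappa$.

(a) Let $\Psi$ have type $E_6$, and let $y$ be the orthogonal projection of $\kappa$ to $\langle\Psi\rangle$. If $y$ is zero or a root, then $\Psi\cap\kappa^\perp$ contains an $A_5$. Otherwise it has type $D_5$, with radical spanned by $y$. In every case it contains an $A_4$.

(b) Let $\Psi=\{x_a+x_b\}+\{0,z\}$ have type $D_5$ or $D_7$. If $\kappa.z=1$, we can add $z$ to some of the $x_a$ to make all $x_a.\kappa$ equal. So in this case, and also if $\kappa=z$, the set $\Psi\cap\kappa^\perp$ contains an $A_4$. Otherwise, any three $x_a$ with the same product with $\kappa$ give an $A_3$ in $\kappa^\perp$ whose span has radical $\{0,z\}$ and hence does not contain $\kappa$. Thus $\rho(\Psi)\geq1$ for $D_5$. For $D_7$ we find an $A_4$ or two orthogonal copies of such an $A_3$, so $\rho(\Psi)\geq2$.

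\emph{Types $D_9$ and $D_8$.} By \eqref{eq:rho} and Lemma \ref{lem:edges}, observation (b) rules out $D_5$ for $D_9$. Observations (a) and (b) rule out $E_6$ and $D_7$ for $D_8$.

\emph{Types $D_7$ and $D_8'$.} Since $D_8'$ contains $D_7$, it suffices to show that $\rho(\Phi_{\omega_4})\geq3$ in every frame. The diagram of $\omega_4$ is $A_3+E_6$. By (a) and Lemma \ref{lem:edges}, the $E_6$ alone has $\rho\geq3$ unless $\kappa=y$. In that case the $A_3$ lies in $\kappa^\perp$ and its span does not contain $\kappa$. It contributes one edge, independent of the two edges coming from an $A_4$ in the $E_6$.

\emph{Type $E_7$.} Here $U^\perp\cong H^3[1]$, and its only root outside $\sigma$ is the generator $u_0$ of the radical. We must rule out $D_7$, $E_6$ and $\omega_5$.

Every subspace of $U^\perp$ of codimension at most one contains a copy of $H^2[1]$, and hence an $A_5$ inside $\sigma$. So $\rho(\sigma)\geq3$ with respect to any set of type $D_7$. By \eqref{eq:rho}, the two sets meet.

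The span of an $E_6$ meets $U^\perp$ in dimension at least three. This intersection is not totally isotropic, since the span is $H^2N$. So it contains at least two roots, and one of them lies in $\sigma$.

Suppose that $\Phi_{\omega_5}\cap\sigma=\emptyset$ in some frame. If $u_0$ lies in one component of $\Phi_{\omega_5}$, then the five frame vectors of the other component have the same product with $u_0$. Two of them then induce the same form on $U$, and their sum lies in $\sigma$. Hence $u_0\notin\Phi_{\omega_5}$, and so $\Phi_{\omega_5}\cap U^\perp=\emptyset$. Thus $\ell_1,\dots,\ell_5$ are distinct, and so are $\ell_6,\dots,\ell_{10}$. Every nonzero element of $U^*$ is a difference of two of the latter five, so $z_5\in U^\perp$.

For $0\neq u\in U$ write $w(u)=w_1+w_2$ according to the two groups of five. Since $w_1$ is even, $q(u)\equiv\binom{w_1}2+\binom{w_2}2$. The term $\binom{w_i}2$ is even exactly when the three forms missing from the $i$-th group agree on $u$. This happens for exactly one $u\neq0$. So $U$ has at most two roots, whereas $H[1]$ has four.

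\emph{Type $E_8$.} Suppose that $\Phi_{\omega_1+\omega_5+\omega_9}$ is disjoint from $\sigma$, and hence from $U^\perp$. Then both $\ell_2,\dots,\ell_5$ and $\ell_6,\dots,\ell_9$ exhaust $U^*$. As before $z_9\in U^\perp$, so $\ell_1=0$. All nonzero elements of $U$ then have weight $4$ or $5$. This contradicts $U\cong H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
By Proposition \ref{prop:ADE}, the only components of $\Db(Y)$ that can appear in the table of Theorem \ref{thm:all} have type $E_8$, $D_9$, $E_7$, $D_8$, $D_8'$ or $D_7$.

Suppose that there is no such component. Then $\nd(Y)=10$, so $\omega_{10}$ is conjugate to an ample class, and $d(Y)=10$ by Lemma \ref{lem:small}. Moreover $Y$ contains none of the six configurations. Indeed, each of them reduces to a closed subset of $\Db(Y)$ with invariant less than $10$.

Suppose that $\sigma$ is such a component. By Proposition \ref{prop:ADE}, $Y$ contains a configuration of the type of $\sigma$. Any of the six configurations on $Y$ reduces to a subset of $\sigma$, because its span has dimension at least seven while $\dim\sigma^\perp\leq3$. The six types have $120,72,63,56,56,42$ elements. So the type of $\sigma$ is the first one that occurs on $Y$. Now Theorem \ref{thm:all} gives $\nd(Y)$, and Propositions \ref{prop:upper} and \ref{prop:lower} give $d(Y)$.
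\end{proof}

\section{An Enriques surface with five half fibers}\label{sec:five}

\begin{lemma}\label{lem:five}
Let $Y$ have a genus one fibration whose only reducible fiber is a double fiber of type $\tE_7$. Then $\nd(Y)=5$.
\end{lemma}
\begin{proof}
Let $f$ be the half fiber. Its components span a primitive sublattice $E_7\oplus\ZZ f$ of $f^\perp\cong E_8\oplus\ZZ f$. By Theorem \ref{thm:janssen}, their reductions generate a closed set $\sigma\subseteq\Db(Y)$ of type $\tE_7$. Put $U=\sigma^\perp\cong[1][0]$. This is the radical of $\langle\sigma\rangle$, and it contains $\bar f$.

Every element of $\Db(Y)\cap\bar f^\perp$ lifts to a root of $f^\perp$. By Lemma \ref{lem:lift} this root is, up to sign, a sum of components of fibers. Hence $\Db(Y)\cap\bar f^\perp=\sigma$. In particular, neither of the two roots of $U$ lies in $\Db(Y)$.

The component $\sigma'\supseteq\sigma$ has at least $126$ elements, so it belongs to case (O). The two roots of $U$ lie in its span but not in $\sigma'$, so they lie in its radical. As they span $U$, we get $\sigma'^\perp=U$ and $\sigma'=\sigma$. Any other component would lie in $U$. So $\Db(Y)=\sigma$, and Theorem \ref{thm:all} applies.
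\end{proof}

\begin{proposition}\label{prop:five}
Over every algebraically closed field of characteristic two there is an Enriques surface as in Lemma \ref{lem:five}.
\end{proposition}
\begin{proof}
We first construct a rational surface with such a fibration. Fix $c\in k\setminus\{0,1\}$ and consider
\[y^2+sxy=x^3+s^3tx+cs^5t\quad\text{in }\PP(1,1,2,3).\]
The discriminant is $s^{10}t(t+cs)$. By Tate's algorithm this is a del Pezzo surface of degree one whose only singularity is an $E_7$ point at $s=x=y=0$. Resolve it and blow up the point $P=(0:1:1:1)$. On the resulting surface $Z$, the curve $s=0$ gives an anticanonical divisor $D$ of type $\tE_7$.

The curves $x=t^2+st+\lambda s^2$ miss the $E_7$ point and are double at $P$. Substituting $y=t^3+sy'$ and dividing by $s^2$ turns them into
\begin{multline*}
y'^2+(t^2+st+\lambda s^2)y'\\
=\lambda t^4+\lambda st^3+(1+\lambda+\lambda^2)s^2t^2+(c+\lambda+\lambda^2)s^3t+\lambda^3s^4.
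\end{multline*}
Such a curve is reducible only if there is a solution $y'=\alpha t^2+\beta st+\gamma s^2$. Comparing the first three coefficients gives $\alpha^2+\alpha=\lambda$, $\beta=\alpha^2$ and $\gamma=1+\lambda+\lambda\alpha$. The fourth then gives $c=1$. So all these curves are irreducible.

Together with $2D$ they are the fibers of a genus one fibration $Z\to\PP^1$. The double fiber is tame because $H^1(Z,\mathcal O_Z)=0$. The fibration is elliptic, since the reducible fibers of a rational quasi-elliptic surface have total rank eight. Its smooth fibers are double covers of $\PP^1$ with two branch points, and hence ordinary.

Let $J$ be its Jacobian, a rational elliptic surface with the same fiber types \cite[\S4.3]{CDL}. Choose a point $\lambda_1$ with smooth fiber. Let $R$ be the henselian local ring at $\lambda_1$, with uniformizer $\pi$. The Frobenius kernel of $J_R$ is $\mu_2$. The free diagonal quotient
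\[\bigl(J_R\times_R\operatorname{Spec}R[\sqrt\pi]\bigr)/\mu_2\]
is a regular model of a $J$-torsor and has an irreducible double fiber. This fiber is tame, because $H^1(\mathcal O)$ of the quotient is a direct summand of a free $R$-module.

By Ogg--Shafarevich theory, any finite collection of local torsors under a rational Jacobian elliptic surface comes from a global torsor which is locally trivial elsewhere \cite[\S4.6]{CDL}. So there is a relatively minimal torsor $Y\to\PP^1$ which is locally isomorphic to this quotient at $\lambda_1$, and to $Z$ at all other points. It has $\chi(\mathcal O_Y)=\chi(\mathcal O_J)=1$ and exactly two multiple fibers, both double and tame. The canonical bundle formula gives $K_Y\equiv0$, so $Y$ is an Enriques surface. Its only reducible fiber is the double fiber of type $\tE_7$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:values}]
Theorem \ref{thm:all} excludes the value $6$. Theorem \ref{thm:odd} excludes $1,2,3,5$ in characteristic not two. The values $1,2,3$ occur by \cite{MMV1,MMV2}, and the values $4,7,8,9,10$ by \cite{MRS2}. The value $5$ occurs by Lemma \ref{lem:five} and Proposition \ref{prop:five}.
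\end{proof}

\end{document}
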